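# Ergodic embeddings of arbitrary continuous factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa proved that if a continuous subfactor $M\subset\mathcal M$ contains a maximal abelian subalgebra of $\mathcal M$, then it contains a copy of the hyperfinite II₁ factor $R$ with trivial relative commutant in $\mathcal M$. We show that, for infinite $M$, the factor $R$ can be replaced by *any* continuous factor, under a strictly weaker hypothesis. In particular, any two continuous factors admit an irreducible bimodule. We also show that the converse of Popa's theorem is false, and we prove his conjecture on mean value ergodicity for free group factors.

## 1. Introduction

Von Neumann algebras have separable predual, apart from one ultraproduct in §5. Embeddings are unital and normal. *Continuous* means not of type I, and AFD means approximately finite dimensional. We write $M^\infty=M\bar\otimes B(\ell^2)$, and $\mathrm{tr}$ for the normalized trace on matrices.

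Following [Po21], an inclusion of factors $M\subset\mathcal M$ is

- *ergodic* if $M'\cap\mathcal M=\mathbb C$;
- *MV-ergodic* if $\overline{\mathrm{co}}^{\,w}\{uxu^*:u\in U(M)\}$ meets $\mathbb C$ for every $x\in\mathcal M$;
- *$N$-ergodic*, for a factor $N$, if some embedding $\pi:N\to M$ has $\pi(N)'\cap\mathcal M=\mathbb C$;
- *AFD-ergodic* if it is $N$-ergodic for some AFD factor $N$;
- *MASA-ergodic* if $M$ contains a maximal abelian subalgebra of $\mathcal M$.

### Previous results

For continuous $M$,
$$\text{MASA-ergodic}\Rightarrow R\text{-ergodic}\Rightarrow\text{AFD-ergodic}\Rightarrow\text{MV-ergodic}\Rightarrow\text{ergodic}.$$
The first implication is the main theorem of [Po21] (Theorem 1.2). It shows that every continuous factor contains an ergodic copy of $R$ and embeds ergodically into $R^\infty$. Earlier ergodic AFD subfactors were constructed in [Po81, Po84, Lo].

An ergodic inclusion with a faithful normal conditional expectation is MASA-ergodic. This follows from [Po81], [Ma25] and the solution of the bicentralizer problem [HoM]; see also [Ma26, Zh]. Zhou [Zh] derives AFD-ergodicity from a Poisson boundary condition when $M$ is infinite. He also reports ergodic embeddings of continuous factors into the AFD III₁ factor, in a preliminary version that I have not seen.

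In all these existence theorems, the source or the target of the embedding is AFD.

### New results

**Theorem A.** *Let $M\subset\mathcal M$ be an inclusion of factors, with $M$ continuous and infinite.*

1. *If it is MASA-ergodic, or merely $R$-ergodic, then it is $N$-ergodic for every continuous factor $N$.*
2. *If it is MV-ergodic, then it is $N$-ergodic for every factor $N$ of type III₁.*

*In both cases there is a continuum of such embeddings, no two of which are unitarily conjugate in $\mathcal M$. If instead $M$ is of type II₁, the same hypotheses give the same conclusions for $M^\infty\subset\mathcal M^\infty$.*

Taking $N$ to be AFD shows that $R$-ergodicity in (1) and MV-ergodicity in (2) are also necessary. The case $M=\mathcal M$ gives the following.

**Corollary.** *Every continuous factor embeds ergodically into every infinite continuous factor. Any two continuous factors $N,M$ admit a continuum of inequivalent irreducible $N$–$M$ bimodules.*

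The bimodules are $L^2M\otimes\ell^2$, with $N$ acting through an ergodic embedding into $M^\infty$.

The three hypotheses in Theorem A are all different.

**Theorem B.**

1. *There is an ergodic inclusion $M\subset\mathcal M$ with $M\cong R$ and $\mathcal M\cong R^\infty$ that is not MASA-ergodic. Its amplification $M^\infty\subset\mathcal M^\infty$ is also $R$-ergodic and not MASA-ergodic.*
2. *There is an ergodic, hence MV-ergodic, inclusion of infinite continuous AFD factors that is not $N$-ergodic for any II₁ factor $N$.*

Thus the converse of Popa's theorem is false, and Kadison's problem on maximal abelian subalgebras has a negative answer even for hyperfinite factors.

**A conflicting claim.** Theorem B contradicts Theorem A(1) of the preprint [Ma26], which asserts that AFD-ergodicity implies MASA-ergodicity. The proof of Lemma 1.1 there uses the identity $\|\xi\|=\|\xi-\xi\circ E\|+\|\xi\circ E\|$, for a normal functional $\xi$ and a conditional expectation $E$. This identity fails for every state $\xi\ne\xi\circ E$. The result for inclusions with expectation, obtained as above from [Ma25] and [HoM], is not contradicted.

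Popa's ergodic copy of $R$ can be chosen to contain a MASA of $\mathcal M$ [Po21, Theorem 6.4]. The next result shows that this is impossible for general $N$ in Theorem A.

**Theorem C.** *Let $N=L(\mathbb F_t)$, $1<t\le\infty$. For every hyperfinite II₁ subfactor $L\subset N$, the inclusion $N\subset\langle N,e_L\rangle$ is not MV-ergodic. No embedding of $N$ into an AFD factor is $R$-ergodic or MASA-ergodic.*

The first assertion proves Conjecture 7.1 of [Po21]. The second applies to the Poisson boundaries of [DP], which answers the question preceding that conjecture for free group factors. It was known that $N\subset\langle N,e_L\rangle$ is not AFD-ergodic [GP], and that this persists after amplification when $L$ is compressible [Po25].

## 2. Quoted results

Besides textbook facts and Popa's theorem, we use the following.

**(Q1)** [Po21, Corollary 2.6]. Let $M\subset\mathcal M$ be MV-ergodic, $F\subset\mathcal M_*$ a finite set of functionals vanishing at $1$, and $\varepsilon>0$. There are $u_1,\dots,u_k\in U(M)$ with $\|\frac1k\sum_i\varphi(u_i^*\cdot u_i)\|<\varepsilon$ for all $\varphi\in F$.

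**(Q2)** Every continuous factor contains $R$ with a normal conditional expectation. This is clear in type II. In type III there is a faithful normal state with centralizer of type II₁ [HS, Theorem 11.1].

Every III₁ factor contains the AFD III₁ factor $\mathcal R_1$ with a normal conditional expectation [HMu, Theorem 3.5]. It therefore contains every AFD factor $P$ in this way, because $P\bar\otimes\mathcal R_1\cong\mathcal R_1$ [Ha].

**(Q3)** [Co]. Commutants of AFD factors are AFD. An AFD factor $P$ admits nets of unital completely positive (ucp) maps $\alpha_j:P\to M_{n_j}$ and $\beta_j:M_{n_j}\to P$ with $\beta_j\alpha_j\to\mathrm{id}$ pointwise σ-weakly.

**(Q4)** Glimm's lemma [BO, §1.7]. If a unital C\*-algebra $A\subset B(K)$ contains no nonzero compact operator, every ucp map $A\to M_n$ is a point-norm limit of maps $V^*(\cdot)V$, with $V:\mathbb C^n\to K$ an isometry. The statement is local, so it reduces to the separable case.

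**(Q5)** Excision [AAP, Proposition 2.2]. Let $f$ be a pure state on a von Neumann algebra, $F$ a finite subset of the algebra, and $\varepsilon>0$. There is a projection $p\neq0$ with $\|pyp-f(y)p\|<\varepsilon$ for $y\in F$. (Take a spectral projection of an excising element.)

**(Q6)** Mycielski's theorem [Ke, 19.1]. Let $X$ be a nonempty Polish space without isolated points, and let $Z\subset X^2$ be comeager. There is a Cantor set in $X$ all of whose pairs of distinct points lie in $Z$.

**(Q7)** [MM, Corollary 17]. There is a universal $c>0$ such that every $\Lambda$-Lipschitz function $f:U(\ell)^n\to\mathbb R$ satisfies $\mathbb P(f>\mathbb Ef+t)\le e^{-c\ell t^2/\Lambda^2}$ for Haar measure. The metric is the $\ell^2$-sum of the unnormalized Hilbert–Schmidt metrics.

## 3. Proof of Theorem A

The main step is the following.

**Theorem 3.1.** *Let $P_0\subset\mathcal M_0$ be ergodic, with $P_0$ a continuous AFD factor. Let $N$ be a continuous factor containing a copy of $P_0$ as the range of a normal conditional expectation $E$. Then there is a continuum of embeddings $N\to P_0^\infty$ that are ergodic in $\mathcal M_0^\infty$ and pairwise not unitarily conjugate there.*

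We prove that a generic embedding is ergodic. Nearly ergodic embeddings are dense in a weak topology, but weak limits need not be normal. Convex combinations improve weak approximation to approximation in predual norm. A convex combination of *disjoint* nearly ergodic embeddings is in turn close to a nearly ergodic embedding.

Until §3.4, put $P=P_0^\infty$ and $\mathcal M=\mathcal M_0^\infty$, acting on a separable Hilbert space $H$.

### 3.1. The space of embeddings

Let $\mathcal U$ be the set of all ucp maps $N\to P$. Its *weak topology* is that of pointwise σ-weak convergence.

Let $\mathcal U_n\subset\mathcal U$ consist of the normal maps. Give it the *u-topology*, in which $\Phi_i\to\Phi$ if $\|\varphi\circ\Phi_i-\varphi\circ\Phi\|\to0$ for all $\varphi\in P_*$. A dense sequence in $P_*$ identifies $\mathcal U_n$ with a closed subset of $(N_*)^{\mathbb N}$, so $\mathcal U_n$ is Polish. Mazur's theorem in the spaces $(N_*)^k$ gives:

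> **(M)** If $\mathcal S\subset\mathcal U_n$ is weakly dense in $\mathcal U$, then its convex hull is u-dense in $\mathcal U_n$.

Let $\mathcal E\subset\mathcal U_n$ be the set of embeddings, with the u-topology. Fix a faithful normal state $\psi$ on $P$ and a countable strongly dense subgroup $\Gamma\subset U(N)$. By the multiplicative domain theorem, $\Phi\in\mathcal U_n$ lies in $\mathcal E$ exactly when $\psi(\Phi(w)^*\Phi(w))=1$ for all $w\in\Gamma$. These functions of $\Phi$ are lower semicontinuous and at most $1$. So $\mathcal E$ is a $G_\delta$, hence Polish.

For $\varphi\in\mathcal M_*$ and $\pi,\rho\in\mathcal E$, put
$$\delta_\varphi(\pi,\rho)=\max\{|\varphi(T)|:T\in\mathcal M,\ \|T\|\le1,\ T\pi(x)=\rho(x)T\text{ for all }x\in N\}.$$
This function is upper semicontinuous. Indeed, $\pi_n\to\pi$ implies $\pi_n(w)\to\pi(w)$ \*-strongly for every unitary $w$, so a weak cluster point of intertwiners is an intertwiner.

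Call $\pi,\rho$ *disjoint* if they have no nonzero intertwiner in $\mathcal M$. The disjoint pairs form a $G_\delta$ in $\mathcal E^2$. For $\varphi(1)=0$ and $\varepsilon>0$, define the open set
$$G(\varphi,\varepsilon)=\{\pi\in\mathcal E:\delta_\varphi(\pi,\pi)<\varepsilon\}.$$
The embeddings that are ergodic in $\mathcal M$ form the intersection of countably many of these sets.

Let $(\pi_i)$ be a finite or countable family in $\mathcal E$. Choose isometries $s_i\in P$ with $\sum s_is_i^*=1$, and set $\bigoplus\pi_i=\sum s_i\pi_i(\cdot)s_i^*$. We write $\rho^{(\infty)}$ for the sum of infinitely many copies of $\rho$.

If $a_i\in P$ and $\sum a_i^*a_i=1$, then $v=\sum s_ia_i$ is an isometry and $v^*(\bigoplus\pi_i)v=\sum a_i^*\pi_ia_i$. Every isometry $v\in P$ is a strong limit of unitaries $w_n\in P$: take projections $p_n\uparrow1$ with $1-p_n$ infinite, and extend $vp_n$ to a unitary. Consequently
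$$\|\varphi(w_n^*\cdot w_n)-\varphi(v^*\cdot v)\|\to0\quad(\varphi\in\mathcal M_*),\qquad w_n^*\Big(\bigoplus\pi_i\Big)w_n\xrightarrow{\ u\ }\sum a_i^*\pi_ia_i.\tag{3.1}$$

### 3.2. Two density lemmas

The C\*-algebra $N$ has a faithful irreducible representation $\sigma$ on a Hilbert space $K$, possibly nonseparable. To see this, fix a nonzero projection $p_0\in N$, finite if $N$ is of type II. Every nonzero closed ideal contains $p_0$, so a pure state with value $1$ at $p_0$ has a faithful GNS representation. Since $N$ has no minimal projections, $\sigma(N)$ contains no nonzero compact operator.

Let $\Omega\subset\mathcal U$ be nonempty and weakly open, and let $\Phi\in\Omega$. Use (Q3), and apply (Q4) to $\alpha_j\Phi$. For every sufficiently large $j$, the set $\Omega$ then contains a map
$$\Psi=\beta_j(V^*\sigma(\cdot)V),\qquad V:\mathbb C^{n_j}\to K\text{ an isometry}.\tag{3.2}$$

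**Lemma 3.2.** *For every $\rho\in\mathcal E$, the $U(P)$-orbit of $\rho^{(\infty)}$ is u-dense in $\mathcal U_n$ and weakly dense in $\mathcal U$.*

*Proof.* The maps $\sum a_k^*\rho(\cdot)a_k$ with $\sum a_k^*a_k=1$ form a convex set $\mathcal C$. By (3.1), it lies in the u-closure of the orbit. By (M), it suffices to approximate each map (3.2) by elements of $\mathcal C$, in norm on a given finite set $F\subset N$ containing $1$.

Write $\beta=\beta_j$. Fix a unit vector $\eta\in K$, and let $f$ be the corresponding pure state of $N$. By Kadison transitivity, choose $b_i\in N$ with $\sigma(b_i)\eta=V\delta_i$. The matrix $[\beta(e_{ii'})]$ is positive, so $\beta(e_{ii'})=\sum_lc_{li}^*c_{li'}$ for finitely many $c_{li}\in P$. Thus
$$\Psi(x)=\sum_{l,i,i'}f(b_i^*xb_{i'})\,c_{li}^*c_{li'}.$$

Apply (Q5) to the elements $y=b_i^*xb_{i'}$, $x\in F$, and obtain a projection $p\in N$. As $P$ is a factor, there are partial isometries $t_k\in P$ with $\rho(p)t_k=t_k$ and $\sum t_k^*t_k=1$. For these $y$,
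$$\Big\|\sum_kt_k^*\rho(y)t_k-f(y)1\Big\|<\varepsilon.$$
Put $a_{kl}=\sum_i\rho(b_i)t_kc_{li}$. Then $\|\sum a_{kl}^*\rho(x)a_{kl}-\Psi(x)\|\le C\varepsilon$ on $F$, where $C$ depends only on the $c_{li}$. In particular $h=\sum a_{kl}^*a_{kl}$ is close to $1$ in norm. Replacing $a_{kl}$ by $a_{kl}h^{-1/2}$ finishes the proof. ∎

**Lemma 3.3.** *Each $G(\varphi,\varepsilon)$ is weakly dense in $\mathcal U$.*

*Proof.* For a σ-weakly open set $O\subset P$ meeting the unit ball, let $\Omega_O$ be the set of $\Phi\in\mathcal U$ that send some contraction of $N$ into $O$. This set is weakly open.

It is also weakly dense. If $g\in O$ is a contraction, then $\beta_j\alpha_j(g)\in O$ for large $j$. By Kaplansky's theorem, $V^*\sigma(\cdot)V$ maps the unit ball of $N$ onto a dense subset of the unit ball of $M_{n_j}$. So the map (3.2) lies in $\Omega_O$ for large $j$.

The set $\mathcal E$ is nonempty because $N$ embeds in $B(\ell^2)$. It is therefore weakly dense, by Lemma 3.2. Fix a nonempty weakly open $\Omega$. For every finite family $\mathcal O$ of sets $O$ as above, choose
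$$\pi_{\mathcal O}\in\mathcal E\cap\Omega\cap\bigcap_{O\in\mathcal O}\Omega_O.$$

Suppose that no $\pi_{\mathcal O}$ lies in $G(\varphi,\varepsilon)$. Choose contractions $T_{\mathcal O}\in\pi_{\mathcal O}(N)'\cap\mathcal M$ with $|\varphi(T_{\mathcal O})|\ge\varepsilon$, and let $T$ be a σ-weak cluster point of this net.

Let $g\in U(P)$ and $\xi,\eta\in H$. A contraction weakly close to $g$ is \*-strongly close to $g$. Hence, for large $\mathcal O$, there is $y\in\pi_{\mathcal O}(N)$ with $\|y\xi-g\xi\|$ and $\|y^*\eta-g^*\eta\|$ as small as we like. From $\langle T_{\mathcal O}y\xi,\eta\rangle=\langle T_{\mathcal O}\xi,y^*\eta\rangle$ we obtain $Tg=gT$.

So $T\in P'\cap\mathcal M=\mathbb C$. This contradicts $|\varphi(T)|\ge\varepsilon$ and $\varphi(1)=0$. ∎

### 3.3. Disjointness and the Baire argument

**Lemma 3.4.** *The disjoint pairs form a dense $G_\delta$ in $\mathcal E^2$.*

*Proof.* Disjointness passes to multiples and to unitary conjugates. By Lemma 3.2, it suffices to find one disjoint pair.

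Let $\rho_1=1\otimes\sigma_0$, where $\sigma_0$ is a normal representation of $N$ on $\ell^2$.

Let $(\hat H,\rho_2,v)$ be the minimal Stinespring dilation of the map $x\mapsto E(x)\otimes1\in P\subset B(H)$. The algebra $P'$ acts normally on $\hat H$ by $y\cdot\rho_2(x)v\xi=\rho_2(x)vy\xi$. Since $P$ is infinite, $H\cong H^{\oplus\infty}$ as a $P'$-module. So $\hat H$ both contains $H$ and embeds in $H$, and the two modules are isomorphic. After identifying them, we have $\rho_2\in\mathcal E$ and $v\in P$. Moreover $\rho_2(N)vH$ is total in $H$, and $\rho_2(a)v=v(a\otimes1)$ for $a\in P_0$.

Suppose that $0\ne T\in\mathcal M$ satisfies $T\rho_2(x)=\rho_1(x)T$ for all $x$. Then $Tv\ne0$, and $Tv(a\otimes1)=(1\otimes\sigma_0(a))Tv$ for $a\in P_0$. The polar part of $Tv$ implements an isomorphism between nonzero corners of
$$(P_0\otimes1)'\cap\mathcal M=1\otimes B(\ell^2)\qquad\text{and}\qquad\rho_1(P_0)'\cap\mathcal M=\mathcal M_0\bar\otimes\sigma_0(P_0)'.$$
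The first factor is of type I and the second is continuous. This is a contradiction. ∎

*Proof of Theorem 3.1.* No embedding is disjoint from itself, so $\mathcal E$ has no isolated points. By (Q6), there is a sequence $(\theta_i)$ of pairwise disjoint embeddings.

We show that $G=G(\varphi,\varepsilon)$ is u-dense. Let $W\subset\mathcal U_n$ be nonempty and u-open. By Lemma 3.3 and (M), $W$ contains a finite convex combination $\sum\lambda_i\pi_i$ with $\pi_i\in G$. Since $G$ is open in $\mathcal E$, Lemma 3.2 lets us assume that $\pi_i$ is conjugate to $\theta_i^{(\infty)}$. The $\pi_i$ are then pairwise disjoint.

Let $\pi=\bigoplus\pi_i$ and $v=\sum\lambda_i^{1/2}s_i$. Let $T\in\pi(N)'\cap\mathcal M$ be a contraction. Then $s_i^*Ts_j=0$ for $i\ne j$, and $s_i^*Ts_i$ commutes with $\pi_i(N)$. Therefore
$$|\varphi(v^*Tv)|\le\sum\lambda_i\,\delta_\varphi(\pi_i,\pi_i)<\varepsilon.$$
By both parts of (3.1), $w_n^*\pi w_n\in G\cap W$ for large $n$.

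By Baire's theorem, the ergodic embeddings form a dense $G_\delta$ in $\mathcal E$. Finally, apply (Q6) to the set of disjoint pairs of ergodic embeddings. ∎

### 3.4. Deduction of Theorem A

The next lemma is a variant of Zhou's argument for AFD-ergodicity [Zh].

**Lemma 3.5.** *If $M$ is infinite and $M\subset\mathcal M$ is MV-ergodic, then it is AFD-ergodic.*

*Proof.* Let $\varphi\in\mathcal M_*$ vanish at $1$, and take $u_1,\dots,u_k$ as in (Q1). Choose isometries $s_1,\dots,s_k\in M$ with $\sum s_is_i^*=1$. Put $v=k^{-1/2}\sum s_iu_i$ and $F=\mathrm{span}\{s_is_j^*\}\cong M_k$.

Every element of $F'\cap\mathcal M$ has the form $T=\sum s_izs_i^*$ with $\|z\|=\|T\|$, and then $v^*Tv=\frac1k\sum u_i^*zu_i$. So for a unitary $w\in M$ strongly close to the isometry $v$, the restriction of $\varphi$ to $(w^*Fw)'\cap\mathcal M$ has norm less than $\varepsilon$.

For any matrix subfactor $F\subset M$, the inclusion $F'\cap M\subset F'\cap\mathcal M$ is isomorphic to $M\subset\mathcal M$, so we can iterate. Let $(\varphi_n)$ be dense among the normal functionals vanishing at $1$. We obtain increasing matrix subfactors $F_n\subset M$ with $\|\varphi_n|_{F_n'\cap\mathcal M}\|<1/n$. Then $\bigvee F_n$ is ergodic in $\mathcal M$. ∎

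*Proof of Theorem A.* If $M$ is infinite, then $M\subset\mathcal M$ is isomorphic to $M^\infty\subset\mathcal M^\infty$. So in all cases it suffices to treat the amplified inclusion.

In (1), there is an ergodic copy $P_0\subset M$ of $R$, by hypothesis or by Popa's theorem. Apply Theorem 3.1 and (Q2).

In (2), MV-ergodicity passes to the amplification, by first averaging over the unitaries of $B(\ell^2)$. So we may assume that $M$ is infinite. Lemma 3.5 gives an ergodic AFD subfactor $P_0\subset M$. It is continuous, since an ergodic type I subfactor would equal $\mathcal M$, and hence $M$. Again apply Theorem 3.1 and (Q2). ∎

## 4. Proof of Theorem B

We construct a pure state on a tensor product of two UHF algebras. Each finite stage is purified inside a subalgebra of the next stage, chosen so that abelian (or tracial) subalgebras of one side can hardly detect it. The idea comes from quantum data hiding [DLT, HLSW, VC].

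Let $\mathcal D$ be either the class of abelian von Neumann algebras or the class of finite ones. Let $\phi$ be a normal state on a von Neumann algebra $X$. Call a normal completely positive map $\Phi:D\to X$ *admissible* if $D\in\mathcal D$, $\Phi(1)\le1$, and $\phi\circ\Phi\le\tau$ for some normal tracial state $\tau$ on $D$. For $f\in(X\bar\otimes X)_*$, put
$$[f]=\sup_{\Phi\text{ admissible}}\max\big(\|f\circ(\Phi\otimes\mathrm{id})\|,\ \|f\circ(\mathrm{id}\otimes\Phi)\|\big).$$
This is a seminorm. Taking $D=\mathbb C$ shows that it dominates the norms of both marginals of $f$.

**Lemma 4.1.** *Let $r\ge1$ and $\varepsilon>0$. There are a matrix algebra $M_m$, a faithful state $\phi$ on it, and an embedding $\theta$ of $M_r$ into the centralizer of $\phi\otimes\phi$, such that*
$$f_x=(\phi\otimes\phi)(\theta(x)\,\cdot\,)\quad\text{satisfies}\quad[f_x]\le\varepsilon\|x\|\quad\text{whenever }\mathrm{tr}(x)=0.$$
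*Moreover, $(M_m,\phi)$ has $(M_2,\mathrm{tr})$ as a tensor factor, and $\phi=\mathrm{tr}$ in the abelian case.*

*Proof.* It suffices to make $[f_x]$ arbitrarily small on a fixed basis of the traceless matrices consisting of self-adjoint contractions.

*Abelian case.* Let $m$ be a large multiple of $2r$. Put $\theta(x)=U(x\otimes1)U^*$, with $U$ Haar distributed in $U(m^2)$. For unit vectors $v,w,v',w'\in\mathbb C^m$, the quantity $\langle\theta(x)\,v\otimes w,\,v'\otimes w'\rangle$ has mean zero and is 2-Lipschitz in $U$. By (Q7), its modulus exceeds $t$ with probability at most $4e^{-cm^2t^2/8}$.

The unit sphere of $\mathbb C^m$ has a $\frac18$-net with at most $17^{2m}$ points. So for large $m$, some $U$ gives the bound $t$ on all quadruples from the net and for all basis elements $x$. This implies the bound $2t$ on all quadruples of unit vectors. By singular value decomposition,
$$|f_x(a\otimes b)|\le2t\,\mathrm{tr}(|a|)\,\mathrm{tr}(|b|).$$

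If $D$ is abelian, the elements $z=\sum p_j\otimes b_j$, with $(p_j)$ a finite partition of unity by projections and $\|b_j\|\le1$, are norm dense in the unit ball of $D\otimes M_m$. For these elements,
$$|f_x((\Phi\otimes\mathrm{id})(z))|\le2t\sum_j\mathrm{tr}(\Phi(p_j))\le2t.$$
The other side is symmetric, so $[f_x]\le2t$.

*Finite case.* Let $\mathbb C^m=\bigoplus_{i=0}^{L-1}H_i$ with $\dim H_i=2^{i+1}r$, and let $p_i$ be the projection onto $H_i$. Let $\phi$ have density $(L\dim H_i)^{-1}$ on $H_i$.

For $0\le q\le2L-2$, the space $K_q=\bigoplus_{i+j=q}H_i\otimes H_j$ consists of some number $n_q$ of summands of equal dimension. The density of $\phi\otimes\phi$ is scalar on $K_q$, with total weight $n_q/L^2$. Define $\theta$ on each $K_q$ as a Haar random conjugate of $x\mapsto x\otimes1$.

Fix $J\geq1$. For $s=\theta(x)$, put
$$s_0=\sum_{|j-j'|\le J}(1\otimes p_j)\,s\,(1\otimes p_{j'}).$$
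Each entry of a Haar conjugate of a traceless $d\times d$ contraction has second moment at most $d/(d^2-1)\le2/d$. On $K_q$, the operator $s_0$ retains a fraction at most $(2J+1)/n_q$ of the entries. Thus
$$\mathbb E\,(\phi\otimes\phi)(s_0^2)\le\sum_q\frac{n_q}{L^2}\cdot\frac{2(2J+1)}{n_q}\le\frac{4(2J+1)}L.\tag{4.1}$$

Let $\Phi:(D,\tau)\to M_m$ be admissible, and put $h=f_x\circ(\Phi\otimes\mathrm{id})$. Write $\|z\|_2^2=(\tau\otimes\phi)(z^*z)$. The Cauchy–Schwarz and Kadison–Schwarz inequalities give $|h(z)|\le\|z\|_2$. Since $s$ is self-adjoint and lies in the centralizer, $h$ is hermitian. Hence also $|h(z)|\le\|z^*\|_2$.

Let $\|z\|\le1$ and $z_{jj'}=(1\otimes p_j)z(1\otimes p_{j'})$. These blocks are mutually orthogonal for $\|\cdot\|_2$. Because $\tau$ is a trace,
$$\|z_{jj'}\|_2^2=2^{j-j'}\|z_{jj'}^*\|_2^2.$$
Split $z=z_++z_0+z_-$ according to whether $j'-j>J$, $|j'-j|\le J$, or $j'-j<-J$. Then $\|z_+\|_2\le2^{-J/2}$ and $\|z_-^*\|_2\le2^{-J/2}$. Also $h(z_0)=(\phi\otimes\phi)\big(s_0\,(\Phi\otimes\mathrm{id})(z)\big)$. Consequently
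$$\|h\|\le2^{1-J/2}+(\phi\otimes\phi)(s_0^2)^{1/2}.$$
The same bound holds on the other side, since $|i-i'|=|j-j'|$ within each $K_q$. Choose $J$ large, then $L$ large, and use (4.1) summed over the basis. ∎

*Proof of Theorem B.*

**Step 1: a pure state.** We recursively choose matrix algebras with states $(X_n,\phi_n)$, and states $\omega_n$ on $C_n=B_n\otimes B_n$. Here $B_n=X_1\otimes\dots\otimes X_n$ and $B_0=\mathbb C$.

Given $\omega_n$, choose $r$ and a pure state $\psi_n$ on $C_n\otimes M_r$ extending it. Write, as a finite sum,
$$\psi_n=\omega_n\otimes\mathrm{tr}+\sum_l(g_l\otimes g_l')\otimes\mathrm{tr}(x_l\,\cdot\,),$$
where $g_l,g_l'$ are states on $B_n$ and $\mathrm{tr}(x_l)=0$. Choose $\kappa\ge1$ such that every state on $B_n$ is dominated by $\kappa\,\phi_1\otimes\dots\otimes\phi_n$. Apply Lemma 4.1 with $\varepsilon\kappa\sum_l\|x_l\|\le2^{-n}$, and obtain $(X_{n+1},\phi_{n+1})$ and $\theta$.

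Write $X_{n+1}\otimes X_{n+1}=\theta(M_r)\otimes Y$. Since $\theta(M_r)$ lies in the centralizer, $\phi_{n+1}\otimes\phi_{n+1}=\mathrm{tr}\otimes\chi$ for a state $\chi$ on $Y$. Define $\omega_{n+1}=\psi_n\otimes\chi$ on $C_{n+1}=C_n\otimes\theta(M_r)\otimes Y$. This state extends $\omega_n$, and
$$\omega_{n+1}-\omega_n\otimes(\phi_{n+1}\otimes\phi_{n+1})=\sum_l(g_l\otimes g_l')\otimes f_{x_l}.\tag{4.2}$$

Let $B$ be the UHF limit of the $B_n$, and let $\omega$ be the resulting state on $B\otimes B$. It is pure. Indeed, a state $\omega'\le2\omega$ agrees with the pure state $\psi_n$ on $C_n\otimes\theta(M_r)$, hence with $\omega$ on every $C_n$.

**Step 2: normality.** Let $(X,\phi)=\bar\bigotimes_n(X_n,\phi_n)$. This AFD factor has $R$ as a tensor factor, so it is continuous. In the abelian case $X=R$. Extend $\omega_n$ by the product state on the remaining factors to a normal state $\tilde\omega_n$ on $X\bar\otimes X$.

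For a state $g$ on $B_n$, consider the ucp map
$$\Theta_g=g\otimes\mathrm{id}\otimes\bigotimes_{k>n+1}\phi_k:X\to X_{n+1}.$$
If $\Phi:D\to X$ is admissible, so is $\kappa^{-1}\Theta_g\Phi$. By (4.2), $\tilde\omega_{n+1}-\tilde\omega_n=\sum_lf_{x_l}\circ(\Theta_{g_l}\otimes\Theta_{g_l'})$. Therefore
$$[\tilde\omega_{n+1}-\tilde\omega_n]\le\kappa\sum_l[f_{x_l}]\le2^{-n}.\tag{4.3}$$

In particular, both marginals of $\tilde\omega_n$ converge in norm, so the marginals of $\omega$ extend to normal states on $X$. Let $(H,\xi)$ be the GNS space of $\omega$. The vectors $(a\otimes b)\xi$ are total. On either copy of $B$, their vector functionals are dominated by normal functionals of $X$. Hence the two representations of $B$ extend normally to commuting copies $M$ and $S$ of $X$.

Purity gives $M\vee S=B(H)$. Thus $M\subset\mathcal M:=S'$ is an ergodic inclusion of continuous AFD factors.

We have $\tilde\omega_n(a\otimes b)\to\langle ab\,\xi,\xi\rangle$ for all $a\in M$ and $b\in S$. This is clear on $\bigcup_k B_k$. It extends by Kaplansky's theorem, the norm convergence of the marginals, and the inequality
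$$|\tilde\omega_n(a\otimes b)|\le\|b\|\,\tilde\omega_n(a^*a\otimes1)^{1/2}$$
together with its symmetric version. So (4.3) gives:

> For every admissible $\Phi:D\to M$, the functional $d\otimes b\mapsto\langle\Phi(d)b\,\xi,\xi\rangle$ extends to a normal functional on $D\bar\otimes S$.

**Step 3: relative commutants.** Let $D\subset M^\infty$ belong to $\mathcal D$, and fix a faithful normal tracial state $\tau$ on $D$. Let $\Phi_0(d)\in M$ be the $(1,1)$ entry of $d$, and write $\phi\circ\Phi_0=\tau(h\,\cdot\,)$.

For large $C\ge1$, the projection $p=1_{[0,C]}(h)$ satisfies $\zeta:=p(\xi\otimes\delta_1)\ne0$. The map $C^{-1}\Phi_0(p\cdot p)$ is admissible, so $\zeta$ defines a normal positive functional on $D\bar\otimes S$. On the cyclic subspace of $\zeta$, the algebra $D\vee S$ is therefore a nonzero normal quotient of $D\bar\otimes S$.

The algebra $D\bar\otimes S$ has no type I summand. Hence $D\vee S$ is not of type I, and neither is its commutant $D'\cap\mathcal M^\infty$. In particular, $D'\cap\mathcal M^\infty$ is not abelian.

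In the finite case, this proves (2) for the inclusion $M^\infty\subset\mathcal M^\infty$.

In the abelian case, $M^\infty\subset\mathcal M^\infty$ is not MASA-ergodic, although it is $R$-ergodic by Theorem 3.1. Nor is $M\subset\mathcal M$ MASA-ergodic, since a MASA $A$ would give the MASA $A\bar\otimes\ell^\infty$. Finally, $\mathcal M=S'$ is AFD of type II. It is not of type II₁, because ergodic inclusions of II₁ factors are MASA-ergodic [Po81]. So $\mathcal M\cong R^\infty$. ∎

## 5. Proof of Theorem C

The following lemma is a weak form of Popa's compressibility [Po25], valid for every hyperfinite subfactor. The use of random matrices to control hyperfinite subalgebras follows [GP] and [Hay].

**Lemma 5.1.** *There is an even integer $n$ with the following property. Let $N_0=L(\mathbb F_n)*N_1$, where $N_1$ embeds in a tracial matrix ultraproduct. Let $u_1,\dots,u_n$ be the free generators, and let $L_0\subset N_0$ be a hyperfinite II₁ subfactor. Then*
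$$\frac1n\sum_{i=1}^n(-1)^i\,\omega(u_i^*Tu_i)\le\frac12$$
*for every $k$, every state $\omega$ on $N_0\otimes M_k$ with $\omega|_{N_0}=\tau$, and every self-adjoint contraction $T\in L_0\otimes M_k$.*

*Proof.* Fix an even $n\ge1600$ with $cn/400>2\log21$, where $c$ is the constant in (Q7).

Positive elements satisfy $z\le k^2(\mathrm{id}\otimes\mathrm{tr})(z)$. So $\omega$ has a bounded density $h$ with respect to $\tau\otimes\mathrm{tr}$, and $(\mathrm{id}\otimes\mathrm{tr})(h)=1$. By approximation, we may assume that $T\in M_d\otimes M_k$ for a matrix subfactor $M_d\subset L_0$.

For $\ell$ a multiple of $d$, regard $T$ as an element of $M_\ell\otimes M_k$. For $W\in U(\ell)^n$, put
$$Y(W)=\frac1n\sum_i(-1)^iW_i^*TW_i,\qquad f(W)=\sup\{\nu(Y(W)):\nu\ge0,\ \nu|_{M_\ell}\le\mathrm{tr}\}.$$
By Cauchy–Schwarz and the condition on $\nu|_{M_\ell}$,
$$|f(W)-f(W')|\le\frac2n\sum_i\|W_i-W_i'\|_2,\tag{5.1}$$
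where $\|\cdot\|_2$ is normalized. So $f$ is $2/\sqrt{n\ell}$-Lipschitz in the metric of (Q7), independently of $k$.

*The mean of $f$.* For Haar distributed $W$, asymptotic freeness [Vo] shows that $Y(W)$ converges in distribution to
$$Y=\frac1n\sum_i(-1)^iw_i^*T^0w_i\in(L(\mathbb F_n)*M_d)\otimes M_k.$$
Here the $w_i$ are the free generators and $T^0=T-(\mathrm{tr}\otimes\mathrm{id})(T)$. The subtracted term cancels because $n$ is even.

Let $Q$ be the projection onto the span of the reduced words beginning in $M_d\ominus\mathbb C$. Then $T^0=QT^0+(1-Q)T^0Q$, and the projections $w_i^*Qw_i$ are mutually orthogonal. Hence $\|Y\|\le2\|T^0\|/\sqrt n\le\frac1{10}$. Since
$$f(W)\le\|Y\|+k^2(\mathrm{tr}\otimes\mathrm{tr})\big((Y(W)-\|Y\|)_+\big),$$
we get $\limsup_\ell\mathbb Ef\le\frac1{10}$.

*A uniform bound.* For fixed $V\in U(\ell)$, the tuple $VW=(VW_i)_i$ is Haar distributed. By (Q7),
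$$\mathbb P\big(f(VW)>\mathbb Ef+\tfrac1{10}\big)\le e^{-cn\ell^2/400}.$$
The group $U(\ell)$ has a $\frac1{10}$-net for $\|\cdot\|_2$ with at most $21^{2\ell^2}$ points. By (5.1) and the choice of $n$, with probability tending to $1$,
$$\sup_{V\in U(\ell)}f(VW)\le\tfrac12.\tag{5.2}$$

*Passing to the ultraproduct.* Fix bounded matrix models for $N_1$. By [Vo], we can choose tuples $W^{(\ell)}$ that satisfy (5.2) and define, together with these models, a trace-preserving embedding of $N_0$ into an ultraproduct of the $M_\ell$. Any two unital copies of $M_d$ in the ultraproduct are unitarily conjugate. So the image of $T$ is $(V_\ell^*TV_\ell)_\ell$ for some $V_\ell\in U(\ell)$.

Lift the image of $h$ to a bounded positive sequence $(h_\ell)$. Then $g_\ell=(\mathrm{id}\otimes\mathrm{tr})(h_\ell)$ tends to $1$ in $\|\cdot\|_2$ along the ultrafilter. Multiplying $h_\ell$ on both sides by $\max(1,g_\ell)^{-1/2}$, we may assume that $g_\ell\le1$. The functional with density $h_\ell$ is now allowed in the definition of $f$. So the sum in the statement is at most $\lim_\ell f(V_\ell W^{(\ell)})\le\frac12$. ∎

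*Proof of Theorem C.* Let $N=L(\mathbb F_t)$ act normally on $H$ with a unit trace vector $\xi$, and let $L\subset N$ be a hyperfinite II₁ subfactor. We claim that $N'\subset L'$ is not MV-ergodic.

Choose $M_m\subset L$ with $s=1+m^2(t-1)>n+1$. Write $N=N_0\otimes M_m$ and $L=L_0\otimes M_m$. By [Dy, Ra], $N_0\cong L(\mathbb F_s)\cong L(\mathbb F_n)*L(\mathbb F_{s-n})$, so Lemma 5.1 applies.

Suppose that $N'\subset L'$ is MV-ergodic. The vectors $u_i\xi$ are orthonormal. So (Q1) gives $v_1,\dots,v_k\in U(N')$ such that $\zeta=k^{-1/2}\sum_jv_j\xi\otimes\delta_j$ satisfies
$$|\langle(y\otimes1)u_i\zeta,u_{i'}\zeta\rangle|\le\frac{\|y\|}{2n}\qquad(y\in L',\ i\ne i').\tag{5.3}$$
The vector state of $\zeta$ on $N\otimes M_k=N_0\otimes M_{mk}$ restricts to $\tau$ on $N_0$.

Consider the unit vectors $\alpha_\pm=\sqrt{2/n}\,(u_i\zeta)_{(-1)^i=\pm1}$ in $(H\otimes\mathbb C^k)^{n/2}$. Let $\omega_\pm$ be their vector states on $L\otimes M_k$. Lemma 5.1 says that $\|\omega_+-\omega_-\|\le1$.

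Let $\eta_\pm$ represent $\omega_\pm$ in the natural cone of the standard form. By uniqueness of GNS representations, $\langle\eta_+,\eta_-\rangle=\langle y\alpha_+,\alpha_-\rangle$ for a contraction $y$ in the commutant $M_{n/2}(L'\otimes1)$. By (5.3), this number is at most $\frac14$. The Araki–Powers–Størmer inequality then gives
$$\|\omega_+-\omega_-\|\ge\|\eta_+-\eta_-\|^2\ge\tfrac32.$$
This contradiction proves the claim.

For the first assertion, take $H=L^2N$. Conjugation by $J$ carries $N'\subset L'$ onto $N\subset\langle N,e_L\rangle$.

For the second, suppose that $N\subset\mathcal M$ with $\mathcal M$ AFD and $L'\cap\mathcal M=\mathbb C$. Let $H=L^2\mathcal M$. It contains a trace vector for $N$, since $\tau$ extends to a normal state of $\mathcal M$. The AFD factor $\mathcal M'\subset N'$ is ergodic in $L'$. So $N'\subset L'$ is MV-ergodic, contrary to the claim. Hence $N\subset\mathcal M$ is not $R$-ergodic, and by Popa's theorem it is not MASA-ergodic. ∎
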